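\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\id}{\operatorname{id}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Superpolynomial growth of a piecewise linear Hilbert number]{The Hilbert number for piecewise linear vector fields with algebraic discontinuity set\\ grows faster than every polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

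\begin{abstract}
Hilbert's sixteenth problem has a piecewise linear counterpart in which the degree is carried by the discontinuity set. It asks for the maximum number $\CL(n)$ of limit cycles of a planar piecewise linear vector field whose two zones are separated by a branch of an algebraic curve of degree $n$. In response to a problem of Gasull, Novaes proved that $\CL(n)$ grows at least quadratically. Here it is shown that no polynomial bounds $\CL(n)$. More precisely, $\CL(n)\geq n^{\frac1{20}\log\log\log n}$ for all large $n$. The limit cycles are hyperbolic, nested and of crossing type, and the curve is nonsingular and connected. The two vector fields need not vary with $n$. One may take any pair that, when separated by a straight line, has a crossing periodic orbit with two corners, for instance two linear centers. The proof encodes a parametric knapsack problem with many optimal solutions in the return map of a periodic orbit with cubic tangencies.
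\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In the second part of his sixteenth problem, Hilbert asked how many limit cycles a planar polynomial vector field of degree $n$ can have. The supremum of this number is the \emph{Hilbert number} $\CH(n)$, and Smale \cite{Smale} asked whether it is bounded by a polynomial in $n$. For three decades, the best lower bound had the order $n^2\log n$ found by Christopher \& Lloyd \cite{CL}. In 2026, Liu, Qin \& Sun \cite{LQS} obtained a bound of order $n^{2.221}$, Lundberg \cite{Lundberg} reached the order $n^4$, and a proof that $\CH(n)$ is finite was announced in \cite{OAI}.

For piecewise smooth vector fields, the question is nontrivial even when the pieces are linear. With two zones separated by a straight line, three limit cycles were observed numerically by Huan \& Yang \cite{HY} and confirmed by Llibre \& Ponce \cite{LP} in 2012. In 2023, Carmona et al.\ \cite{CFN} proved that there are at most eight crossing limit cycles, and a recent preprint of Xu \& Yu \cite{XY} lowers this bound to three.

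The picture changes once the line is bent. Braga \& Mello \cite{BM} found more than three limit cycles in this way, and Novaes \& Ponce \cite{NP} showed that any number can occur. Thus, a Hilbert-type problem has to restrict the complexity of the curve. Let $\CL(n)$ be the supremum of the number of limit cycles of planar piecewise linear vector fields with two zones separated by a branch of an algebraic curve of degree $n$. Gasull et al.\ \cite{GTZ} proved that $\CL(n)\geq[n/2]$, and Andrade et al.\ \cite{ACCN} gave better bounds in low degrees. Problem 18 of Gasull's list \cite{Gasull} asks for improvements. Novaes \cite{Novaes} used a second order Melnikov function to prove
\[
\CL(2k)\geq k^2+2k+1\quad\text{and}\quad \CL(2k+1)\geq k^2+2k+3\qquad(k>1).
\]
This appears to be the fastest growth published so far. It has the order of the number of coefficients of the curve.

The main result of this paper shows that the true growth is not polynomial at all. Hence, the analogue of Smale's question for $\CL(n)$ has a negative answer. Logarithms are natural.

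\begin{mtheorem}\label{thm:A}
For every sufficiently large $n$,
\[
\CL(n)\geq n^{\frac1{20}\log\log\log n}.
\]
In particular, $\CL(n)/n^k\to\infty$ as $n\to\infty$, for every $k$.
\end{mtheorem}

All these limit cycles can be produced by the curve alone. Given vector fields $Z^{\pm}$ and a real polynomial $P(x,y)$, set
\[
Z_P(x,y)=\begin{cases}Z^+(x,y),&P(x,y)>0,\\ Z^-(x,y),&P(x,y)<0,\end{cases}
\]
with Filippov's convention \cite{Filippov}. A periodic orbit of $Z_P$ is \emph{crossing} if $(Z^+P)(Z^-P)>0$ wherever it meets $\{P=0\}$. It is a \emph{hyperbolic} limit cycle if, in addition, the derivative of its return map is not $1$. The polynomial $P$ will be called \emph{admissible} if $0$ is a regular value of $P$ and $\{P=0\}$ is homeomorphic to $\R$. In that case, the whole real curve is one smooth branch, and it splits the plane into two connected zones. Consider the following condition.

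\begin{itemize}
\item[\bf (H)] The vector fields $Z^{\pm}$ are $C^\infty$ on $\R^2$. For $P=y$, the vector field $Z_P$ has a crossing periodic orbit $\gamma_0$ that meets $\{y=0\}$ at exactly two points, and $Z^+$ and $Z^-$ are linearly independent at both of them.
\end{itemize}

\begin{mtheorem}\label{thm:B}
There is an absolute constant $n_0$ with the following property. Assume {\bf(H)}, let $U$ be a neighbourhood of $\gamma_0$, and let $n\geq n_0$. Then there is an admissible polynomial $P$ of degree $n$ such that $Z_P$ has at least $n^{\frac1{20}\log\log\log n}$ nested hyperbolic crossing limit cycles in $U$.
\end{mtheorem}

For example, the linear centers
\begin{equation}\label{centers}
Z^+=(1-y,\,x)\quad\text{and}\quad Z^-=(-1-y,\,x)
\end{equation}
satisfy {\bf(H)}, with $\gamma_0$ formed by arcs of the circles $x^2+(y\mp1)^2=2$ that join $(1,0)$ and $(-1,0)$. Hence Theorem \ref{thm:B} implies Theorem \ref{thm:A}. By contrast, two linear centers separated by a straight line have no crossing limit cycles (see \cite{JLM} and its references). The constant $n_0$ given by the proof is enormous, so nothing is gained over \cite{ACCN,Novaes} in low degrees.

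The proof has three steps, each with its own antecedents. First, a composition of translations, cubes and cube roots is realized as a limit of return maps. Compositions of translated powers occur in the work of Dumortier \& Roussarie \cite{DR} on canard cycles. This step is closest to \cite{LQS}, where they are realized near a polycycle of saddles of a polynomial vector field. Here, tangencies with the discontinuity curve replace the saddles.

Second, such compositions are made to evaluate sums of iterated Lie brackets. Evaluating formulas by commutators is in the spirit of Ben-Or \& Cleve \cite{BC}, and the interpolation that discards unwanted terms is Ben-Or's (see \cite{NW}).

Third, a parametric knapsack problem with superpolynomially many optimal solutions is constructed. Reading the parameter digit by digit goes back to Carstensen \cite{Carstensen} and Mulmuley \& Shah \cite{MS}, and products of integers are split as in Toom's multiplication (see \cite[Section 4.3.3]{Knuth}). The key point is that many groups of digits can share the same constraints. This step also bears on algebraic complexity (see Remark \ref{rem:tau}).

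Section \ref{sec:tangencies} carries out the first step. Section \ref{sec:proof} contains the other two and the proofs of Theorems \ref{thm:A} and \ref{thm:B}. One computation is deferred to the Appendix.

\section{Limit cycles near a periodic orbit with cubic tangencies}\label{sec:tangencies}

An \emph{elementary map of length $\ell$} is a composition
\begin{equation}\label{elem}
F=F_\ell\circ\cdots\circ F_1\circ F_0,\qquad F_0(u)=u+\beta_0,\qquad F_j(u)=u^{\nu_j}+\beta_j\quad(1\le j\le\ell),
\end{equation}
where $\beta_j\in\R$, $\nu_j\in\{3,1/3\}$ and $\nu_1\cdots\nu_\ell=1$. In particular, $\ell$ is even, and $F=\id$ when all the $\beta_j$ vanish. Elementary maps form a group of increasing homeomorphisms of $\R$. Lengths add under composition and are preserved by inversion.

The map $F$ is \emph{regular} at $u$ if $F_j\circ\cdots\circ F_0(u)>0$ for $0\le j<\ell$. A fixed point $u$ is \emph{simple} if $F$ is regular at $u$ and $F'(u)\neq1$.

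\begin{theorem}\label{thm:host}
Assume {\bf(H)} and let $U$ be a neighbourhood of $\gamma_0$. Suppose that an elementary map of length $\ell$ has at least $m$ simple fixed points. Then, for every $n\geq5\ell+10$, there is an admissible polynomial $P$ of degree $n$ such that $Z_P$ has at least $m$ nested hyperbolic crossing limit cycles in $U$.
\end{theorem}

After conjugating by $F_0$, one may assume that $\beta_0=0$. After inserting a cube followed by a cube root at the beginning, if necessary, one may also assume that $\ell=2d$ with $d$ odd, and that $n\geq5\ell$. Finally, $U$ may be taken to be a thin open annulus around $\gamma_0$.

The first lemma provides a periodic orbit with $\ell$ corners.

\begin{lemma}\label{lem:base}
In suitable affine coordinates, there is a polynomial $Q=y-h(x)$ with $\deg h=d$ such that $Z_Q$ has a crossing periodic orbit $\gamma\subset U$, homotopic to $\gamma_0$ in $U$, that meets $\{Q=0\}$ at exactly $\ell$ points. At each of them, $Z^+$ and $Z^-$ are linearly independent.
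\end{lemma}

\begin{proof}
Choose coordinates in which $\gamma_0$ switches at $o_1=(1,0)$ and $o_2=(0,0)$. Take a transversal section through a point $o$ in the interior of the arc of $\gamma_0$ that arrives at $o_1$. Put $v_\kappa=y-\kappa x$, and let $\Delta(\kappa)$ be the displacement along the section of the orbit of $o$ under $Z_{v_\kappa}$ after one turn. Then $\Delta(0)=0$.

As $\kappa$ varies, the first switching point slides along the incoming orbit with nonzero speed. Since $Z^\pm$ are independent at $o_1$, the outgoing orbit is displaced transversally at first order in $\kappa$. The line $\{v_\kappa=0\}$ always contains $o_2$. Hence the rest of the turn is a local diffeomorphism between transversals that depends smoothly on $\kappa$ and, for every $\kappa$, sends $\gamma_0$ to $\gamma_0$. It follows that $\Delta'(0)\neq0$. Fix a small $\kappa_0>0$ with $\Delta(-\kappa_0)\Delta(\kappa_0)<0$.

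Let $\Pi(v)=\prod_{i=1}^d(v-i\eta)$, with $\eta>0$ small. As $d$ is odd, $\Pi(v_\kappa)$ has the sign of $v_\kappa$ outside the strip $0\le v_\kappa\le d\eta$. Near each of $o_1$ and $o_2$, both vector fields cross the lines $v_\kappa=\mathrm{const}$ in the same direction. Thus, under $Z_{\Pi(v_\kappa)}$, the orbit of $o$ traverses the strip twice, each time switching $d$ times within a time $\CO(\eta)$. Its displacement is $\Delta(\kappa)+\CO(\eta)$, uniformly for $|\kappa|\le\kappa_0$.

Fix $\eta$ so small that this displacement has opposite signs at $\pm\kappa_0$, and replace $\Pi(v_\kappa)$ by $Q=\Pi(v_\kappa)/\delta-x$. For small $\delta>0$, the $2d$ crossings and the two signs persist. By continuity, the orbit of $o$ closes for some $|\kappa|<\kappa_0$. It is as close to $\gamma_0$ as desired, and its switching points are close to $o_1$ or $o_2$. In the coordinates $(v_\kappa,-x)$, the polynomial $Q$ has the stated form.
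\end{proof}

Let $z_1,\ldots,z_\ell$ be the switching points of $\gamma$, in the order of the motion, with indices taken modulo $\ell$. Let $\gamma_j$ be the arc from $z_j$ to $z_{j+1}$, and let $Z_j\in\{Z^+,Z^-\}$ be the vector field along it. A flow box around $\gamma_j$ provides a smooth first integral $\varphi_j$ of $Z_j$ that vanishes on $\gamma_j$, and such that $Z_j$ is a positive multiple of $(-\partial_y\varphi_j,\partial_x\varphi_j)$.

Then $(\varphi_{j-1},\varphi_j)$ are local coordinates at $z_j$, and $Z_{j-1}\varphi_j$ and $Z_j\varphi_{j-1}$ have opposite signs there. Consequently, for some $s_j\in\{\pm1\}$, one has near $z_j$
\begin{equation}\label{corner}
\gamma_{j-1}=\{\varphi_{j-1}=0,\ s_j\varphi_j\geq0\},\qquad
\gamma_j=\{\varphi_j=0,\ s_j\varphi_{j-1}\geq0\}.
\end{equation}
Define the local models
\[
\Phi_j(\phi,\psi)=\pm(\psi-\phi^3)\ \text{ if }\nu_j=3,\qquad
\Phi_j(\phi,\psi)=\pm(\psi^3-\phi)\ \text{ if }\nu_j=1/3.
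\]
By \eqref{corner}, the function $\Phi_j(\varphi_{j-1},\varphi_j)$ has opposite signs on the two arcs at $z_j$. Choose the sign $\pm$ so that it agrees with $Q$ in sign on both.

Write $z=(x,y)$. Arbitrary $3$-jets at distinct points $\zeta_1,\ldots,\zeta_\ell$ are interpolated by a unique polynomial of the form
\begin{equation}\label{interp}
\sum_{j=1}^{\ell}q_j(z)\prod_{i\neq j}|z-\zeta_i|^4,\qquad\deg q_j\le3.
\end{equation}
This polynomial has degree less than $4\ell$ and depends continuously on the points and on the jets. Let $R$ be the one that interpolates the $3$-jets of $\Phi_j(\varphi_{j-1},\varphi_j)$ at the points $z_j$, and put
\[
S=\prod_{j=1}^\ell|z-z_j|^4,\qquad P_*=QS+\e R.
\]
The curve $\{P_*=0\}$ passes through every corner of $\gamma$, and it has a cubic tangency with one of the two arcs there.

\begin{lemma}\label{lem:curve}
For every sufficiently small $\e>0$, the following statements hold.
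\begin{itemize}
\item[(a)] The polynomials $P_*$ and $Q$ have the same sign on $\gamma\setminus\{z_1,\ldots,z_\ell\}$.
\item[(b)] If $\deg\widetilde R<4\ell$ and $(\delta,\widetilde R)$ is close enough to $(0,R)$, then
\[
\widetilde P=(Q+\delta x^{n-4\ell})S+\e\widetilde R
\]
is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
On $\gamma$, near each $z_j$, both $R$ and $QS$ have the sign of $Q$. On the remaining compact part of $\gamma$, the term $QS$ dominates when $\e$ is small. This proves (a).

At $z_j$, the differential of $R$ is $\pm d\varphi_{j-1}$ or $\pm d\varphi_j$, while $\{Q=0\}$ is transversal to both vector fields. Hence $(R,Q)=(\varrho\cos\vartheta,\varrho\sin\vartheta)$ defines local polar coordinates at $z_j$. The leading term of $S$ is a positive definite quartic form. So one can fix disjoint discs $\mathbb D_j=\{\varrho\le\varrho_0\}$ such that $\partial_\varrho S>0$ on $\mathbb D_j\setminus\{z_j\}$.

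Let $\chi$ be a smooth function that vanishes near the points $z_j$ and equals $1$ outside a compact subset of the interior of $\bigcup_j\mathbb D_j$. Since $\deg\widetilde R<\deg S$, the function $\chi\widetilde R/S$ and its gradient are bounded on $\R^2$, uniformly for $\widetilde R$ near $R$. For small $\e$, the function
\[
y-h(x)+\delta x^{n-4\ell}+\e\chi\widetilde R/S
\]
therefore has $y$-derivative at least $1/2$, and its zero set $\Gamma$ is a graph over the whole $x$-axis. For small $\e$ and $\delta$, this graph is $C^1$-close to $\{Q=0\}$ on compact sets. Thus it meets each $\mathbb D_j$ in a single arc, transversal to $\partial\mathbb D_j$ at its two ends.

Outside the interiors of the discs, $\{\widetilde P=0\}$ is regular and coincides with $\Gamma$. It remains to show that it meets each disc in a single regular arc. This property is open, so it suffices to check it for $P_*$. In $\mathbb D_j$,
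\[
P_*=\varrho\,(\e\cos\vartheta+S\sin\vartheta).
\]
The point $z_j$ is a regular zero, because $dP_*=\e\,dR$ there. The other zeros are the solutions of $S(\varrho,\vartheta)=-\e\cot\vartheta$, and they are regular because $\partial_\varrho S>0$. They lie in the open second and fourth quadrants, at most one on each ray.

In each of these quadrants, $-\e\cot\vartheta$ increases from $0$ to $\infty$. So each quadrant contains a zero on $\partial\mathbb D_j$, and exactly one, as there are only two in total. Hence the rays of the quadrant that contain a zero form an interval, and these zeros form an arc from $z_j$ to $\partial\mathbb D_j$. The two arcs together prove (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:host}]
Fix $\e$ as in Lemma \ref{lem:curve}. For small $\eta>0$, put $\eta_0=\eta$ and $\eta_j=\eta_{j-1}^{\nu_j}$. Then $\eta_\ell=\eta_0$, and every $\eta_j$ tends to $0$ with $\eta$. Let $\zeta_j$ be the point near $z_j$ at which $\varphi_{j-1}=0$ and $\varphi_j=\eta_j\beta_j$. Let $R_\eta$ be the polynomial \eqref{interp} that interpolates, at the points $\zeta_j$, the $3$-jets of
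\[
\Phi_j(\varphi_{j-1},\varphi_j-\eta_j\beta_j)-QS/\e,
\]
and set $P_\eta=QS+\e R_\eta$. The $3$-jet of $QS$ at $z_j$ is zero, so $R_\eta\to R$ as $\eta\to0$.

In the coordinates $(\phi,\psi)=(\varphi_{j-1},\varphi_j-\eta_j\beta_j)$, the $3$-jet of $P_\eta$ at the origin is $\e\Phi_j$. By the implicit function theorem, there is a square $\mathbb B_j=\{|\varphi_{j-1}|,|\varphi_j|\le\rho\}$, independent of small $\eta$, in which $\{P_\eta=0\}$ is given by
\[
\psi=G(\phi)\ \text{ if }\nu_j=3,\qquad \phi=G(\psi)\ \text{ if }\nu_j=1/3.
\]
Here $G$ depends on $j$ and $\eta$, and
\begin{equation}\label{G}
G(s)=s^3+\CO(s^4),\qquad G'(s)=3s^2+\CO(|s|^3),
\end{equation}
uniformly in $\eta$. After $\rho$ is reduced, $G'(s)>0$ for $s\neq0$. By Lemma \ref{lem:curve}(a), for small $\eta$ the polynomial $P_\eta$ has the sign of $Q$ in a fixed neighbourhood of the part of $\gamma$ outside the squares.

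Let $u$ range over a compact subset of $(0,\infty)$. Consider the orbit of $Z_{P_\eta}$ that runs along $\gamma_{j-1}$ at the level $\varphi_{j-1}=\eta_{j-1}u$. In $\mathbb B_j$, it moves along a line $\phi=\mathrm{const}$ until it meets the graph above, at a point where the slope is positive and finite. By \eqref{corner}, this is a crossing point. The orbit then moves along a line $\psi=\mathrm{const}$ and does not meet the graph again, since the graph is increasing. It leaves $\mathbb B_j$ along $\gamma_j$ at a level $\varphi_j=\eta_jF_{j,\eta}(u)$, where
\[
F_{j,\eta}(u)=\beta_j+\eta_j^{-1}G(\eta_{j-1}u)\quad\text{or}\quad
F_{j,\eta}(u)=\beta_j+\eta_j^{-1}G^{-1}(\eta_{j-1}u),
\]
according to whether $\nu_j=3$ or $\nu_j=1/3$. By \eqref{G}, $F_{j,\eta}\to F_j$ in $C^1$ as $\eta\to0$.

It follows that the return map of $Z_{P_\eta}$, written in the coordinate $\varphi_0/\eta$, converges to $F$ in $C^1$ near every point at which $F$ is regular. For small $\eta$, the $m$ simple fixed points thus give $m$ distinct hyperbolic crossing limit cycles. They are disjoint Jordan curves homotopic to $\gamma_0$ in the annulus $U$, so they are nested.

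Finally, take $P=P_\eta+\delta x^{n-4\ell}S$, with $\delta\neq0$ so small that these limit cycles persist. This polynomial is admissible by Lemma \ref{lem:curve}(b). Its degree is $n$, because $\deg P_\eta=d+4\ell<n$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

In view of Theorem \ref{thm:host}, the task is to find short elementary maps with many simple fixed points. Sections \ref{sec:lie} and \ref{sec:knapsack} develop the two tools needed for this, Lie brackets and parametric knapsack problems. They are combined in Section \ref{sec:prelim}, and the main results are deduced in Section \ref{sec:final}.

\subsection{Lie brackets of elementary maps}\label{sec:lie}

Let $V$ be a real analytic function on $(0,\infty)$. Write $\len V\le\ell$ if there are an integer $k\geq1$ and a family $F^\tau$ of elementary maps of length at most $\ell$ such that
\begin{equation}\label{family}
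F^\tau(u)=u+\tau^kV(u)+\CO(\tau^{k+1})\qquad(u>0).
\end{equation}
The exponents $\nu_j$ of the family are required to be fixed, and the $\beta_j$ to be polynomials in $\tau$ that vanish at $\tau=0$. Such a family is regular and jointly analytic near $\{\tau=0\}\times(0,\infty)$. So \eqref{family} is locally uniform in $u$ and can be differentiated.

Put $[V_1,V_2]=V_1V_2'-V_1'V_2$ and $E_a(u)=u^{1-a}$. Then
\begin{equation}\label{witt}
[E_a,E_b]=(a-b)E_{a+b}.
\end{equation}

\begin{lemma}\label{lem:len}
Suppose that $\len V_1\le\ell_1$ and $\len V_2\le\ell_2$.
\begin{itemize}
\item[(a)] $\len(c_1V_1+c_2V_2)\le\ell_1+\ell_2$ for all $c_1,c_2\in\R$.
\item[(b)] $\len[V_1,V_2]\le2(\ell_1+\ell_2)$.
\item[(c)] If $a$ and $H$ are positive integers with $a\equiv1\pmod3$ and $a<3^H$, then $\len E_a\le32H^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescaling $\tau$ multiplies $V$ in \eqref{family} by any nonnegative constant, and inverting $F^\tau$ changes its sign. Replacing $\tau$ by powers of $\tau$ makes the orders $k$ of two families equal, and their composition then realizes the sum. This proves (a).

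Let $\id+\phi_1$ and $\id+\phi_2$ be families for $V_1$ and $V_2$, of orders $k_1$ and $k_2$. Their compositions in the two possible orders differ by
\[
\big(\phi_2(u+\phi_1)-\phi_2(u)\big)-\big(\phi_1(u+\phi_2)-\phi_1(u)\big)
=\tau^{k_1+k_2}[V_1,V_2](u)+\CO(\tau^{k_1+k_2+1}).
\]
Composing one of them with the inverse of the other proves (b).

For $a=3^i$, the family $(u^a+a\tau)^{1/a}$ shows that $\len E_a\le2i$. Next, let $a<3^H$ be a sum of at most $2^k$ distinct powers of $3$. If there are at least two of them, split them into two nonempty groups of at most $2^{k-1}$ powers. The two groups have different sums. So \eqref{witt}, (a), (b) and induction on $k$ give $\len E_a\le4^k\cdot2H$. One can take $2^k<2H$, whence $\len E_a\le8H^3$.

A number $a$ as in (c) can be written as $a'+a''$, where $a'$ and $a''$ have only the ternary digits $0$ and $1$, and where $a'\equiv1$ and $a''\equiv0\pmod3$. In particular, $a'\neq a''$. If $a''\neq0$, one more bracket gives (c).
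\end{proof}

\subsection{Parametric knapsack problems}\label{sec:knapsack}

Let $\Xi_1,\ldots,\Xi_N$ be finite sets, with functions $a_t,w_t:\Xi_t\to\Z_{\geq0}$ and $c_t:\Xi_t\to\R$. For $\xi=(\xi_1,\ldots,\xi_N)\in\Xi=\Xi_1\times\cdots\times\Xi_N$, put $a(\xi)=\sum_ta_t(\xi_t)$, and define $w(\xi)$ and $c(\xi)$ likewise. Given an integer $b$, consider the problem
\begin{equation}\label{knap}
\text{maximize }\ \lambda\,a(\xi)-c(\xi)\quad\text{subject to}\quad\xi\in\Xi,\ \ w(\xi)=b.
\end{equation}
A point $\xi$ is \emph{exposed} if it is the unique solution of \eqref{knap} for some $\lambda\in\R$.

From now on, $q\geq2$ and $r$ are integers, and
\begin{equation}\label{param}
D=2^{q-1},\qquad p=qD^2,\qquad N=p^D,\qquad K=N^2,\qquad r\geq N^N.
\end{equation}
Notice that $N$ is even, $N\geq64$ and $N\geq q$.

\begin{proposition}\label{prop:knap}
There is a problem \eqref{knap} with
\[
|\Xi_t|\le r^{5K/2},\qquad a_t\le3^{r^2-r},\qquad 0\le w<r^{6K}\ \text{ on }\Xi,
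\]
that has at least $r^{(q/2-6)K}$ exposed points.
\end{proposition}

The idea is as follows. The digits of $\lambda$ are the rows of $q$ square arrays. A row can be read from $\lambda$ once the earlier rows have been subtracted, and Lagrange multipliers transmit this subtraction column by column. All $q$ arrays share the same $2K$ multipliers, so the range of $w$ does not grow with $q$. The price is that an element of $\Xi_t$ must record the data that the earlier arrays have left on the multipliers it uses. The arrays are interleaved so that little needs to be recorded.

\subsubsection*{Rows, entries and addresses}
Let $J$ be the set of words of length $D$ in the alphabet $\{1,\ldots,p\}$, and identify $J$ with $\{1,\ldots,N\}$ by a fixed bijection. A \emph{row} is a pair $(j,s)$ with $1\le j\le q$ and $s\in J$, and $j$ is its \emph{round}. The row $(j,s)$ receives the number $i=(j-1)N+s$, so that the rows are $1,\ldots,A$ with $A=qN$. An \emph{entry} is a pair $e=(i,x)$, where $i$ is a row and $x\in J$.

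For $e=((j,s),x)$, cut $s$ and $x$ into consecutive blocks of length $2^{j-1}$ and interleave them:
\[
\pi(e)=s^{(1)}x^{(1)}s^{(2)}x^{(2)}\cdots.
\]
This word of length $2D$ is the \emph{address} of $e$. There are $K$ addresses, and each of them belongs to exactly one entry of each round. Write $e'\prec e$ if $\pi(e')=\pi(e)$ and $e'$ belongs to an earlier round than $e$.

Given $t\in J$, call a word of $J$ \emph{$(j,t)$-good} if one of its blocks of length $2^{j-1}$ uses only letters that occur in $t$. Such a word is also $(j',t)$-good for every $j'\le j$. Define
\[
\CR_t=\{(j,s):\ s\text{ is $(j,t)$-good}\},\qquad
\CE_t=\{((j,s),x):\ x\text{ is $(j,t)$-good}\}.
\]

\begin{lemma}\label{lem:closed}
The following statements hold.
\begin{itemize}
\item[(a)] Every row lies in some $\CR_t$. Moreover, $|\CR_t|\le N$ and $|\CE_t|\le K$.
\item[(b)] If $i\in\CR_t$ and $(i',x')\prec(i,x)$, then $(k,x')\in\CE_t$ for every row $k<i'$.
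\item[(c)] If $e\in\CE_t$ and $(i',x')\prec e$, then $i'\in\CR_t$.
\end{itemize}
\end{lemma}

\begin{proof}
The row $(j,s)$ lies in $\CR_s$. A good word contains one of the at most $D$ letters of $t$, so there are at most $D^2p^{D-1}=N/q$ good words. This gives (a).

Suppose that $((j',s'),x')\prec((j,s),x)$ and that $s$ or $x$ is $(j,t)$-good. Then one of the consecutive blocks of length $2^{j-1}$ of the common address uses only letters of $t$. Since $j'<j$, this block is a union of blocks of length $2^{j'}$, each consisting of a block of $s'$ followed by a block of $x'$. Hence both $s'$ and $x'$ are $(j',t)$-good. This gives (c). It also gives (b), because a row $k<i'$ has round at most $j'$.
\end{proof}

\subsubsection*{The data of the problem}
Let $\CC$ be the set of polynomials in one variable of degree less than $N/2$ with coefficients in $\{0,\ldots,r-1\}$. Then $|\CC|=r^{N/2}$. Each $f\in\CC$ is determined by the integer $f(r)<r^{N/2}$, and $0\le f(x)<r^2$ for $x=1,\ldots,N$. By Lagrange interpolation,
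\begin{equation}\label{toom}
f(r)g(r)=\sum_{x=1}^N\Lambda_xf(x)g(x)\quad(f,g\in\CC),\qquad
\Lambda_x=\prod_{\substack{1\le y\le N\\ y\neq x}}\frac{r-y}{x-y},
\end{equation}
and $|\Lambda_x|\le r^N$. Introduce the scales
\[
M=r^{4N},\quad \theta_i=M^{A-i},\quad \kappa_i=M^{(A+1)(A-i)+1},\quad d_i=\kappa_i\theta_i,\quad d_i'=\kappa_i/M.
\]
For all rows $i<k$ and every row $l$, they satisfy
\begin{equation}\label{scales}
\kappa_i\theta_k\le\frac{d_i}M,\qquad
\kappa_k\theta_l\le\frac{d_i'}M,\qquad
d_k'\le\frac{d_i'}M,\qquad
d_l'\le\frac{d_l}M.
\end{equation}

For $t\in J$, let $\Xi_t$ be the set of all
\[
\xi=\big((f_i)_{i\in\CR_t},(v_e)_{e\in\CE_t}\big),\qquad f_i\in\CC,\quad v_e\in\{0,\ldots,r^2-1\}.
\]
By Lemma \ref{lem:closed}(a), $|\Xi_t|\le r^{K/2}r^{2K}$. To each entry attach the two expressions
\begin{equation}\label{rho}
\rho_{(i,x)}=\kappa_i\Lambda_x\sum_{k<i}\theta_kv_{(k,x)},\qquad \rho'_{(i,x)}=d_i'f_i(x).
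\end{equation}
Define $a_t(\xi)=\sum_{i\in\CR_t}\kappa_if_i(r)$ and
\begin{align*}
c_t(\xi)={}&\sum_{i\in\CR_t}\Big(\frac{d_i}2f_i(r)^2-\sum_{x\in J}f_i(x)\sum_{e'\prec(i,x)}\rho_{e'}(\xi)\Big)\\
&+\sum_{e=(i,x)\in\CE_t}\Big(\frac{d_i'}2v_e^2+v_e\sum_{e'\prec e}\rho'_{e'}(\xi)\Big).
\end{align*}
By Lemma \ref{lem:closed}(b) and (c), only coordinates of $\xi$ occur in this formula. Also,
\[
a_t\le AM^{A^2}r^{N/2}\le r^{4N(A^2+1)}\le3^{r^2-r},
\]
because $r\le3^r$ and $4N(A^2+1)<N^6\le r$.

Next, define vectors $L_t(\xi),L_t'(\xi)\in\Z^K$, indexed by the addresses $\alpha$, by
\[
L_t(\xi)_\alpha=\sum_{\substack{i\in\CR_t,\ x\in J\\ \pi(i,x)=\alpha}}f_i(x),\qquad
L_t'(\xi)_\alpha=\sum_{\substack{e\in\CE_t\\ \pi(e)=\alpha}}v_e.
\]
Their coordinates lie in $[0,qr^2)$. Let $w_t(\xi)$ be the integer whose digits in base $r^3$ are these $2K$ coordinates, taken in a fixed order. Since $Nqr^2\le r^3$, no carries occur in the sum $w=\sum_tw_t$. Thus $0\le w<r^{6K}$ on $\Xi$, and the value of $w$ determines both $\sum_tL_t$ and $\sum_tL_t'$.

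\subsubsection*{The exposed points}
A \emph{configuration} is a list $g=(g_1,\ldots,g_A)\in\CC^A$. The substitution $f_i=g_i$, $v_{(i,x)}=g_i(x)$ defines a point $\xi^g_t\in\Xi_t$ for each $t$. Let $\rho_e(g)$ and $\rho'_e(g)$ be the values of \eqref{rho} under this substitution, and set
\begin{equation}\label{mult}
\lambda(g)=\sum_{i=1}^A\theta_ig_i(r),\qquad
\mu(g)_\alpha=\sum_{\pi(e)=\alpha}\rho_e(g),\qquad
\mu'(g)_\alpha=\sum_{\pi(e)=\alpha}\rho'_e(g).
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:max}
For every configuration $g$ and every $t\in J$, the point $\xi_t^g$ is the unique maximizer on $\Xi_t$ of
\[
\Psi_t=\lambda(g)\,a_t-c_t-\langle\mu(g),L_t\rangle+\langle\mu'(g),L_t'\rangle.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:knap}]
The size bounds have already been checked. By Lemma \ref{lem:max}, $\xi^g=(\xi_1^g,\ldots,\xi_N^g)$ is the unique maximizer of $\sum_t\Psi_t$ on $\Xi$. On the set $\{w=w(\xi^g)\}$, this sum differs from $\lambda(g)a-c$ by a constant. Hence $\xi^g$ is exposed for $b=w(\xi^g)$.

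By Lemma \ref{lem:closed}(a), the map $g\mapsto\xi^g$ is injective. There are $|\CC|^A=r^{qK/2}$ configurations, and $w$ takes at most $r^{6K}$ values. So at least $r^{(q/2-6)K}$ of the points $\xi^g$ share the same value $b$.
\end{proof}

\subsection{A preliminary result}\label{sec:prelim}

\begin{proposition}\label{prop:fixed}
Assume \eqref{param} with $q\geq14$. Then some elementary map of length at most $r^{9K}$ has at least $r^{(q/2-7)K}$ simple fixed points.
\end{proposition}

\begin{proof}
Take the problem given by Proposition \ref{prop:knap}. Let $\xi^1,\ldots,\xi^B$ be $B=r^{(q/2-6)K}$ of its exposed points, numbered so that they are the unique solutions for parameters $\lambda_1<\cdots<\lambda_B$.

First choose signs $\sigma_t:\Xi_t\to\{\pm1\}$, and put $\sigma(\xi)=\prod_t\sigma_t(\xi_t)$. For independent uniformly random signs, two distinct points of $\Xi$ receive opposite values of $\sigma$ with probability $1/2$. So the signs can be fixed in such a way that the sequence $\sigma(\xi^1),\ldots,\sigma(\xi^B)$ changes sign at least $(B-1)/2\geq r^{(q/2-7)K}$ times.

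Next, put
\[
\hat a_1=3\big(a_1+3^{r^2-r}+1\big)+1,\qquad \hat a_t=3a_t+1\quad(t\geq2).
\]
These functions take positive values that are less than $3^{r^2}$ and congruent to $1$ modulo $3$, and $\hat a_1>\hat a_t$ for $t\geq2$. Since a Vandermonde matrix is invertible, there are real numbers $h_s$, for $1\le s\le r^{6K}$, such that
\begin{equation}\label{filter}
\sum_sh_s\,s^{k}=\begin{cases}1,&k=b,\\0,&k\neq b,\end{cases}\qquad(0\le k<r^{6K}).
\end{equation}
For a parameter $T>0$, define
\[
V_{s,t}=\sum_{\xi\in\Xi_t}\sigma_t(\xi)\,s^{w_t(\xi)}\exp\big(-Tc_t(\xi)\big)\,E_{\hat a_t(\xi)}
\]
and
\begin{equation}\label{V}
V=\sum_sh_s\,\big[\cdots\big[[V_{s,1},V_{s,2}],V_{s,3}\big],\ldots,V_{s,N}\big].
\end{equation}

By Lemma \ref{lem:len}, $\len V_{s,t}\le\ell_0=32r^6r^{5K/2}$. Each further bracket in \eqref{V} replaces a length bound $\ell$ by $2(\ell+\ell_0)$. So each iterated bracket has length at most $2^{N+1}\ell_0$. Therefore, for every $T$,
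\[
\len V\le r^{6K}\,2^{N+1}\ell_0\le r^{9K}.
\]

Now expand \eqref{V} by means of \eqref{witt} and \eqref{filter}. This gives
\[
V(u)=u^{a_*}\sum_{\xi\in\Xi,\ w(\xi)=b}\sigma(\xi)\,C(\xi)\exp\big(-Tc(\xi)\big)\,u^{-3a(\xi)},
\]
where $a_*$ is a constant and
\[
C(\xi)=\prod_{t=2}^N\big(\hat a_1(\xi_1)+\cdots+\hat a_{t-1}(\xi_{t-1})-\hat a_t(\xi_t)\big)>0.
\]
At $u_k=\exp(-T\lambda_k/3)$, the term of the sum indexed by $\xi$ equals
\[
\sigma(\xi)\,C(\xi)\exp\big(T(\lambda_ka(\xi)-c(\xi))\big).
\]
For large $T$, the term with $\xi=\xi^k$ dominates all the others together. Fix $T$ so large that $V(u_k)$ has the sign $\sigma(\xi^k)$ for every $k$.

Let $F^\tau$ be a family \eqref{family} for $V$, of length at most $r^{9K}$. For small $\tau>0$, the map $F^\tau$ is regular on $[u_B,u_1]$, and $F^\tau(u_k)-u_k$ has the sign $\sigma(\xi^k)$ for every $k$. By Sard's theorem, there is a constant $\beta$, small enough to preserve these signs, such that all zeros of $F^\tau+\beta-\id$ on $[u_B,u_1]$ are nondegenerate. The elementary map $F^\tau+\beta$ then has a simple fixed point for each sign change.
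\end{proof}

\begin{remark}\label{rem:tau}
Replace the brackets in \eqref{V} by ordinary products, and $E_{\hat a_t}$ by $u^{a_t}$. The same argument yields a sum of $r^{6K}$ products of $N$ polynomials, each with at most $r^{5K/2}$ monomials, that has at least $r^{(q/2-7)K}$ positive roots. Since $q$ is arbitrary, Proposition \ref{prop:knap} is incompatible with Koiran's real $\tau$-conjecture \cite{Koiran}. The connection between that conjecture and vertices of polygons was studied in \cite{KPTT}. This by-product is not pursued here.
\end{remark}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:final}

For each $q$, let $N$ and $K$ be as in \eqref{param}, and put $n_q=N^{10KN}$. Given a large $n$, let $q$ be the largest integer with $n_q\le n$, and take
\[
r=\big\lfloor n^{1/(10K)}\big\rfloor\geq N^N.
\]
Then $n\geq r^{10K}\geq5r^{9K}+10$. By Proposition \ref{prop:fixed} and Theorem \ref{thm:host}, there is an admissible polynomial $P$ of degree $n$ such that $Z_P$ has at least
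\[
m=r^{(q/2-7)K}
\]
nested hyperbolic crossing limit cycles in $U$.

It remains to estimate $m$ as $n\to\infty$. One has $\log n_q=10N^3\log N$ and $\log N=2^{q-1}\log(q4^{q-1})$, so $\log\log\log n_q=(1+o(1))\,q\log2$. Since $n_q\le n<n_{q+1}$,
\[
q=(1+o(1))\frac{\log\log\log n}{\log2}.
\]
Moreover, $r\to\infty$, so $10K\log r=(1+o(1))\log n$. Hence
\[
\frac{\log m}{\log n}=(1+o(1))\frac q{20}=(1+o(1))\frac{\log\log\log n}{20\log2}.
\]
As $\log2<1$, this exceeds $\frac1{20}\log\log\log n$ for all $n\geq n_0$, where $n_0$ does not depend on $Z^\pm$ or $U$. This proves Theorem \ref{thm:B}. Applying it to the linear centers \eqref{centers} proves Theorem \ref{thm:A}.\qed

\section*{Appendix: Proof of Lemma \ref{lem:max}}

Fix $g$ and $t$, and write $\lambda,\mu,\mu'$ for the quantities in \eqref{mult}. Let $\xi=((f_i),(v_e))\in\Xi_t$. Collecting terms, one has
\[
\Psi_t(\xi)=\sum_{i\in\CR_t}\psi_i(\xi)+\sum_{e\in\CE_t}\psi_e'(\xi),
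\]
where, for $e=(i,x)$ in the second line,
\begin{align*}
\psi_i(\xi)&=\kappa_i\lambda f_i(r)-\frac{d_i}2f_i(r)^2-\sum_{x\in J}f_i(x)\Big(\mu_{\pi(i,x)}-\sum_{e'\prec(i,x)}\rho_{e'}(\xi)\Big),\\
\psi'_e(\xi)&=-\frac{d_i'}2v_e^2+v_e\Big(\mu'_{\pi(e)}-\sum_{e'\prec e}\rho'_{e'}(\xi)\Big).
\end{align*}

\subsection*{Completing the squares}
The multiplier $\mu_{\pi(i,x)}$ is the sum of $\rho_{(i,x)}(g)$ and of the terms $\rho_{e'}(g)$ with $e'\prec(i,x)$ or $e'\succ(i,x)$. By \eqref{toom},
\[
\sum_{x\in J}f_i(x)\rho_{(i,x)}(g)=\kappa_if_i(r)\sum_{k<i}\theta_kg_k(r).
\]
This cancels the contribution of the rows $k<i$ to $\kappa_i\lambda f_i(r)$. The row $k=i$ contributes $d_if_i(r)g_i(r)$. Therefore
\[
\psi_i(\xi)-\psi_i(\xi_t^g)=-\frac{d_i}2\big(f_i(r)-g_i(r)\big)^2+I_1+I_2+I_3,
\]
where
\begin{align*}
I_1&=\big(f_i(r)-g_i(r)\big)\sum_{k>i}\kappa_i\theta_k\,g_k(r),\\
I_2&=-\sum_{x\in J}\big(f_i(x)-g_i(x)\big)\sum_{(i',x')\succ(i,x)}\ \sum_{k<i'}\kappa_{i'}\theta_k\,\Lambda_{x'}\,g_k(x'),\\
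I_3&=\sum_{x\in J}f_i(x)\sum_{(i',x')\prec(i,x)}\ \sum_{k<i'}\kappa_{i'}\theta_k\,\Lambda_{x'}\big(v_{(k,x')}-g_k(x')\big).
\end{align*}
Similarly, for $e=(i,x)$, the identity $\rho'_e(g)=d_i'g_i(x)$ gives
\[
\psi'_e(\xi)-\psi'_e(\xi_t^g)=-\frac{d_i'}2\big(v_e-g_i(x)\big)^2+I_4+I_5,
\]
where
\begin{align*}
I_4&=\big(v_e-g_i(x)\big)\sum_{(i',x')\succ e}d'_{i'}\,g_{i'}(x'),\\
I_5&=-v_e\sum_{(i',x')\prec e}d'_{i'}\big(f_{i'}(x')-g_{i'}(x')\big).
\end{align*}

\subsection*{Estimating the remainders}
Suppose that $\xi\neq\xi_t^g$. Let $\delta$ be the largest of the numbers $d_i$ with $f_i\neq g_i$ and the numbers $d_i'$ with $v_{(i,x)}\neq g_i(x)$ for some $x$. Distinct elements of $\CC$ take distinct integer values at $r$. So the square terms above add up to at most $-\delta/2$.

Expand $I_1,\ldots,I_5$ into single summands. Each summand is a scale factor times at most three numbers of absolute value at most $r^N$. By \eqref{scales}, the scale factor of a nonzero summand is at most $\delta/M$:
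\begin{itemize}
\item in $I_1$, one has $f_i\neq g_i$ and $k>i$, so $\kappa_i\theta_k\le d_i/M\le\delta/M$;
\item in $I_2$, one has $f_i\neq g_i$ and $i'>i$, so $\kappa_{i'}\theta_k\le d_i/M\le\delta/M$;
\item in $I_3$, one has $v_{(k,x')}\neq g_k(x')$ and $i'>k$, so $\kappa_{i'}\theta_k\le d_k'/M\le\delta/M$;
\item in $I_4$, one has $v_e\neq g_i(x)$ and $i'>i$, so $d'_{i'}\le d_i'/M\le\delta/M$;
\item in $I_5$, one has $f_{i'}\neq g_{i'}$, so $d'_{i'}\le d_{i'}/M\le\delta/M$.
\end{itemize}
Over all rows and entries, $I_1$ contributes at most $A^2$ summands. The sums $I_2$ and $I_3$ together contribute at most $A\cdot N\cdot q\cdot A=A^3$, and $I_4$ and $I_5$ together at most $ANq=A^2$. Since $M=r^{4N}$ and $6A^3\le6N^6<r^N$, it follows that
\[
\Psi_t(\xi)-\Psi_t(\xi_t^g)\le-\frac\delta2+3A^3r^{3N}\frac\delta M<0.
\]
This proves Lemma \ref{lem:max}.\qed

\end{document}
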